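\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\go}{\mathring{g}}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\newcommand{\uxi}{\underline{\xi}}
\newcommand{\ueta}{\underline{\eta}}
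\newcommand{\Op}{\operatorname{Op}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\rat}[2]{\langle #1:#2\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Well-posedness under the null condition]{Well-posedness below the Smith--Tataru exponent for quasilinear wave equations satisfying the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasilinear wave equation $g^{\al\bt}(u,\pr u)\pr_\al\pr_\bt u=F(u,\pr u)$ satisfying the nonlinear null condition is locally well-posed, in two and three space dimensions, strictly below the Sobolev exponent of Smith and Tataru. This was conjectured by Tataru in 2002, and was known for the timelike minimal surface equation. The gain is a small absolute constant. The unknown may be vector valued, the data may be large, and uniqueness is unconditional. For equations of the form $g^{\al\bt}(\pr u)\pr_\al\pr_\bt u=0$, the null condition is also necessary for such a gain. The main step is an estimate for null forms on a background for which no bound on $\pr g$ in $L^1L^\infty$ is available. Its proof uses neither a parametrix nor the Eikonal equation.
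\end{abstract}

\maketitle

\section{Introduction}

In this paper, we prove a conjecture of Tataru \cite{ICM} on the local well-posedness of the quasilinear wave equation
\begin{equation}\label{eq}
g^{\al\bt}(u,\pr u)\pr_\al\pr_\bt u=F(u,\pr u),\qquad (t,x)\in\R\times\R^n,\quad n=2,3,
\end{equation}
for initial data $(u,\pr_tu)|_{t=0}$ in $\HH^s=H^{s+1}\times H^s$. Thus $s$ is the regularity of the metric $g$, and the scaling exponent is $s=n/2$.

Let us first recall what is known without any structural assumption. The classical energy estimate reads
\begin{equation}\label{classical}
\norm{(u,\pr u)(t)}_{H^s}\les \exp\left(C\int_0^t\big(1+\norm{\pr^2u}_{L^\infty}\big)\right)\norm{(u,\pr u)(0)}_{H^s}.
\end{equation}
With the Sobolev embedding, it gives well-posedness for $s>n/2+1$, see \cite{HKM}. Strichartz estimates on rough backgrounds control the integral in \eqref{classical} with fewer derivatives, see \cite{BC}, \cite{Ta}, \cite{KR}. In this way, Smith and Tataru \cite{ST} obtained well-posedness for $s>s_n$, where
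$$s_2=\frac74,\qquad s_3=2.$$
These exponents cannot be lowered in general, by the examples of Lindblad \cite{Li} and Ohlmann \cite{Oh}.

In these examples a wave steepens through its own effect on the metric. This mechanism is absent if $g=g(u,p)$ satisfies the \emph{null condition}
\begin{equation}\label{nullintro}
\frac{\pr g^{\al\bt}}{\pr p_\ga}(u,p)\,\xi_\al\xi_\bt\xi_\ga=0\quad\textrm{whenever}\quad g^{\al\bt}(u,p)\xi_\al\xi_\bt=0.
\end{equation}
Tataru conjectured in \cite[Section 3]{ICM} that \eqref{nullintro} implies well-posedness for some $s<s_n$.\footnote{As in \cite{AIT}, the exponents in \cite{ICM} are understood to refer to the differentiated equation, that is, to the regularity of $\pr u$.}

Previous results concern particular geometric equations. For the Einstein vacuum equations, whose null structure is of a different kind, the exponent $s_3=2$ is reached by the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}. The last step of its proof is the Strichartz estimate of Szeftel \cite{Sz}, which holds under very weak assumptions on the solutions of the Eikonal equation. For the timelike minimal surface equation, Ai, Ifrim and Tataru \cite{AIT} went below $s_n$ by $3/8$ of a derivative for $n=2$ and by $1/4$ for $n=3$. Moschidis and Rodnianski \cite{MR} improved this further for $n=3$, in arbitrary codimension. These works use identities specific to minimal surfaces. To our knowledge, no improvement on \cite{ST} was known under \eqref{nullintro} alone.

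We prove the conjecture in general, for $s>s_n-\delta$ with $\delta>0$ independent of the equation. Our $\delta$ is very small, so that for minimal surfaces the exponents of \cite{AIT} and \cite{MR} are much better.\\

We now describe the difficulty. Slightly below $s_n$, one can apply \cite{ST} to regularized solutions on short time intervals, as in \cite{AIT}. For the part $g_\mu$ of the metric at frequency $\mu$, this gives
\begin{equation}\label{lossy}
\norm{\pr g_\mu}_{L^2L^\infty}\les\mu^\ep
\end{equation}
with $\ep>0$ small. However small $\ep$ is, \eqref{classical} is lost, and we have to replace it. The energy flux of a wave $\phi$ is a sum of integrals of the type
\begin{equation}\label{tri}
\int a\,Q(f_\mu,\phi)\,\psi\,dx\,dt,
\end{equation}
where $Q$ is a null form, $f_\mu$ has the size of $g_\mu$, and $\phi,\psi$ may have frequencies much larger than $\mu$. We need to gain a power of $\mu$ in \eqref{tri}. On Minkowski space, this follows from bilinear estimates going back to Klainerman and Machedon \cite{KM}. On a curved background such estimates are usually derived from a parametrix, which \eqref{lossy} is far too weak to provide.

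We proceed differently. Interactions at a small angle are small because $Q$ is a null form. At larger angles we divide $Q$ by the null form $g^{\al\bt}\pr_\al f_\mu\pr_\bt\phi$ and integrate by parts. This is a normal form argument, as in the modified energy method of \cite{AIT}. It produces the integral of $af_\mu\,\square_g\phi\,\psi$, which cannot be estimated directly, since $\square_g\phi$ involves all the frequencies of the metric up to that of $\phi$. But $\square_g\phi$ is itself a sum of null forms. The new integral is therefore again of type \eqref{tri}, with the weight $af_\mu$, and this weight is smaller than $a$ by a power of $\mu$ in a fixed H\"older norm. We estimate \eqref{tri} at once for all H\"older weights and all space-time translates of the three waves. The best constant $A$ in this family of estimates then satisfies $A\les (1+A)^{1/2}$. In particular, no modified energy has to be constructed.

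\section{Assumptions on the equation and main results}

\subsection{The equation}

The unknown $u$ takes values in $\R^m$, and we write
$$w=(u,\pr u),\qquad u[t]=(u(t),\pr_tu(t)),\qquad \norm{u[t]}_{\HH^r}=\norm{w(t)}_{H^r}.$$
Greek indices run from $0$ to $n$, the indices $i,j$ from $1$ to $n$, and $l$ from $1$ to $m$. We denote by $\pr$ the space-time gradient and by $\uxi$ the spatial part of a covector $\xi$.

The functions $g^{\al\bt}=g^{\bt\al}\in\R$ and $F\in\R^m$ of $w=(u,p)$ are smooth on an open set $\OO$ containing $0$, and $F(0)=0$. We assume that $g$ is Lorentzian and that the level sets of $t$ are space-like. After dividing the equation by $-g^{00}$, this means that
\begin{equation}\label{hyp}
g^{00}=-1\quad\textrm{and}\quad h^{ij}=g^{ij}+g^{0i}g^{0j}\textrm{ is positive definite.}
\end{equation}
With $\go^{0j}=2g^{0j}$ and $\go^{ij}=g^{ij}$, we set
$$\square_g=g^{\al\bt}(w)\pr_\al\pr_\bt=-\pr_t^2+\go^{\al j}\pr_\al\pr_j.$$

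\subsection{The null condition}

Let $G_l^{\al\bt\ga}=\pr g^{\al\bt}/\pr p^l_\ga$. The null condition requires that, at every point of $\OO$ and for every $l$,
\begin{equation}\label{null}
G_l^{\al\bt\ga}\xi_\al\xi_\bt\xi_\ga=0\quad\textrm{whenever}\quad g^{\al\bt}\xi_\al\xi_\bt=0.
\end{equation}
It is invariant under multiplication of $g$ by a nonvanishing function of $w$, so that it is not affected by the normalization \eqref{hyp}. Nothing is required of $\pr g/\pr u$ or of the structure of $F$.

\begin{remark}
For timelike minimal graphs, $g$ is proportional to the inverse of ${\bf m}_{\al\bt}+\pr_\al u\cdot\pr_\bt u$, where ${\bf m}$ is the Minkowski metric, and \eqref{null} holds. An example with a quadratic nonlinearity is
$$\square_{\bf m}u=\pr_1u\,\pr_1\pr_2u-\pr_2u\,\pr_1^2u.$$
Here the effect of a low frequency wave on a high frequency wave vanishes only to first order in the angle between them.
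\end{remark}

\subsection{Main results}

For $K\subset\OO$ compact and $M>0$, let $\DD(K,M)$ be the set of data with $\norm{u[0]}_{\HH^s}\leq M$ for which $w(0)$ takes values in $K$. Solutions are understood to satisfy $w(t,x)\in\OO$. A function on $[0,T]\times\R^n$ is called smooth if it belongs to $C^\infty([0,T];H^\infty)$.

\begin{theorem}\label{mainth}
There is an absolute constant $\delta>0$ with the following property. Let $n\in\{2,3\}$, assume \eqref{hyp} and \eqref{null}, and let
$$s_n-\delta<s\leq s_n.$$
For every compact $K\subset\OO$ and every $M>0$, there are $T,C,\eta_0>0$ such that:
\begin{enumerate}
\item For all data in $\DD(K,M)$, equation \eqref{eq} has a solution with $u[\cdot]\in C([0,T];\HH^s)$ and $\norm{u[t]}_{\HH^s}\leq C\norm{u[0]}_{\HH^s}$. It is smooth if the data are in $H^\infty$.
\item For $T'\leq T$, it is the only solution with these data in $C([0,T'];\HH^s)$.
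\item The solution map is continuous from $\DD(K,M)$ to $C([0,T];\HH^s)$. For two data in $\DD(K,M)$ at distance at most $\eta_0$ in $\HH^s$, we have
\begin{equation}\label{lip}
\sup_{0\leq t\leq T}\norm{u[t]-u'[t]}_{\HH^{1/4}}\leq C\norm{u[0]-u'[0]}_{\HH^{1/4}}.
\end{equation}
\end{enumerate}
\end{theorem}

The following converse is elementary. It follows the idea of Lindblad's example \cite{Li}.

\begin{theorem}\label{converse}
Let $n\in\{2,3\}$, $g=g(\pr u)$ and $F=0$. Assume \eqref{hyp}, and assume that \eqref{null} fails at $p=0$. For every $0\leq s<s_n$, there is a sequence of data in $C_c^\infty$ tending to $0$ in $\HH^s$ for which the lifespan of the smooth solution tends to $0$.
\end{theorem}

\begin{remark}
If $g=g(\pr u)$ and $F=0$, the perturbations of an affine solution with gradient $\bar p$ solve the equation with metric $g(\bar p+\cdot)$. By the two theorems, the conclusions of Theorem \ref{mainth} hold for some $s<s_n$ around every affine solution if and only if the null condition holds.
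\end{remark}

In section \ref{sec:main}, we deduce Theorem \ref{mainth} from an energy estimate and from \cite{ST}, and we prove Theorem \ref{converse}. In section \ref{sec:energy}, we derive the energy estimate from a bound for null forms, which is established in section \ref{sec:key}. Two auxiliary results are proved in the appendices.

\section{Proof of Theorem \ref{mainth} and Theorem \ref{converse}}\label{sec:main}

\subsection{Notation}

The letters $\la,\la',\mu,\nu$ denote elements of $\{1,2,4,\dots\}$. We set
$$\rat{\la}{\nu}=\max(\la/\nu,\nu/\la),\qquad\jp{y}=1+|y|,\qquad\tau_yf=f(\cdot-y),$$
and we write $\norm{\cdot}_{p,q}$ for the norm of $L^p_tL^q_x$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For real $\La\geq1$, let $P_{\leq\La}=\chi(|D_x|/\La)$. We set $P_1=P_{\leq1}$, $P_\la=P_{\leq\la}-P_{\leq\la/2}$ for $\la\geq2$, $f_\la=P_\la f$ and $f_{\leq\la}=P_{\leq\la}f$.

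We use three absolute constants
$$0<\delta<\ep<\ka=\frac1{100}.$$
The constant $\ep$ is fixed in \eqref{fixep}, and $\delta$ in \eqref{fixdelta}. In particular $s-1\geq0.74$ and $s-n/2\geq0.49$.

\subsection{Proof of Theorem \ref{mainth}}

\begin{definition}
A smooth solution $u$ on $[0,T]$, $T\leq1$, is called controlled if, on every interval $[0,t]\subset[0,T]$, for all $\mu$ and all smooth $\phi$,
\begin{align}
\norm{\pr w_\mu}_{2,\infty}&\leq\mu^\ep,\label{H1}\\
\norm{\pr\phi_\mu}_{2,\infty}&\leq\mu^{s-1+\ep}\big(\norm{(\phi_\mu,\pr\phi_\mu)}_{\infty,2}+\norm{\square_g\phi_\mu}_{1,2}\big).\label{H2}
\end{align}
\end{definition}

The null condition is used only in the next proposition.

\begin{proposition}\label{prop:energy}
Assume \eqref{null}. Let $K\subset\OO$ be compact, $M>0$ and $s\leq r\leq3$. There are $T_0>0$ and $C_0\geq1$ with the following property. Let $u$ be a controlled solution on $[0,T]$, $T\leq T_0$, such that $w$ takes values in $K$ and $\norm{w(0)}_{H^s}\leq M$. Then
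\begin{equation}\label{en1}
\la^r\norm{w_\la}_{\infty,2}\leq C_0\sum_\nu\rat{\la}{\nu}^{-\ka/2}\nu^r\norm{w_\nu(0)}_{L^2}.
\end{equation}
Moreover, if $v$ is a smooth solution of the linearization of \eqref{eq} at $u$, then for $0\leq t\leq T$
\begin{equation}\label{en2}
\norm{u[t]}_{\HH^r}\leq C_0\norm{u[0]}_{\HH^r},\qquad\norm{v[t]}_{\HH^{1/4}}\leq C_0\norm{v[0]}_{\HH^{1/4}}.
\end{equation}
\end{proposition}

We also need the Strichartz estimates of \cite{ST}, with constants which are polynomial in the size of the solution.

\begin{proposition}\label{prop:ST}
There is an absolute constant $N_0$ with the following property. Let $s_n<\sigma\leq s_n+\ka$ and $R\geq1$. Let $u$ be a smooth solution on $[0,T]$, $T\leq1$, such that $w$ takes values in a compact set $K\subset\OO$ and $\norm{w}_{L^\infty H^\sigma}\leq R$. Then, for all $\mu$ and all smooth $\phi$,
\begin{align*}
\norm{\pr w}_{2,\infty}&\leq CR^{N_0},\\
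\norm{\pr\phi_\mu}_{2,\infty}&\leq CR^{N_0}\mu^{\sigma-1}\big(\norm{(\phi_\mu,\pr\phi_\mu)}_{\infty,2}+\norm{\square_g\phi_\mu}_{1,2}\big),
\end{align*}
where $C$ depends only on the equation, $K$ and $\sigma$.
\end{proposition}

Proposition \ref{prop:energy} is proved in section \ref{sec:energy}, and Proposition \ref{prop:ST} in Appendix \ref{app:ST}. We now deduce Theorem \ref{mainth} with
\begin{equation}\label{fixdelta}
\delta=\frac{\ep}{64N_0+4},\qquad\sigma=s_n+\delta.
\end{equation}
The first two steps follow the regularization scheme of \cite{AIT} and \cite{IT}. We use the classical theory \cite{HKM}: smooth solutions exist locally, are unique, depend smoothly on parameters, and persist with bounds in every $H^r$ as long as $w$ stays in a compact subset of $\OO$ and is bounded in $H^3$.\\

\noindent{\bf Step 1. Data with compact Fourier support.} Consider such data in $\DD(K,M)$. Choose compact sets $K\subset K_1\subset K_2\subset\OO$, each in the interior of the next. There is $\La_0\geq 1$, depending only on $K,K_1,M$, such that $P_{\leq\La}u[0]\in\DD(K_1,M)$ for all real $\La\geq\La_0$. Let $u^\La$ be the corresponding solutions. They equal $u$ for large $\La$, so the family is compact.

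Suppose that on $[0,T]$ all the $u^\La$ exist, that $w^\La$ takes values in $K_2$, and that
\begin{equation}\label{boot}
\norm{w^\La}_{L^\infty H^s}+\La^{s-\sigma}\norm{w^\La}_{L^\infty H^\sigma}+\La^{s+3/4}\norm{\pr_\La w^\La}_{L^\infty H^{1/4}}\leq C_1.
\end{equation}
We claim that all these solutions are controlled if $T$ is small in terms of $C_1,K_2,\La_0$. Constants in the proof of the claim may depend on these quantities.

For $\La\leq\La'$, \eqref{boot} gives $\norm{w^{\La'}-w^\La}_{L^\infty H^{1/4}}\les\La^{1/4-s}$. By interpolation, the difference is $O(\La^{-1/8})$ in $L^\infty H^{s-1/8}$. Using the equation to express $\pr_t^2u$, we get
\begin{equation}\label{close}
\norm{w^{\La'}-w^\La}_{\infty,\infty}+\norm{\pr(w^{\La'}-w^\La)}_{\infty,2}\les\La^{-1/8}.
\end{equation}
Given $\La'$ and $\mu$, take $\La=\min(\La',\La_0\mu^{16})$. The left-hand side of \eqref{close} is then $O(\mu^{-2})$. Thus $\norm{P_\mu\pr(w^{\La'}-w^\La)}_{2,\infty}\les1$ by the Bernstein inequality, and the two wave operators applied to $\phi_\mu$ differ by $O(\norm{\pr\phi_\mu}_{\infty,2})$ in $L^1L^2$.

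We apply Proposition \ref{prop:ST} to $u^\La$, with $R\les\mu^{32\delta}$. In view of \eqref{fixdelta}, $u^{\La'}$ satisfies \eqref{H1} and \eqref{H2} with $\mu^\ep$ replaced by $C\mu^{\ep/2}$. By the Bernstein inequality, it also satisfies them with $\mu^\ep$ replaced by $CT^{1/2}\mu^{3/2}$. For small $T$, the minimum of these two quantities is at most $\mu^\ep$ for all $\mu$. This proves the claim.

Next we apply Proposition \ref{prop:energy} with the set $K_2$, with $r=s,\sigma,3$, and with $v=\pr_\La u^\La$. It bounds the left-hand side of \eqref{boot} by $CC_0M$, where neither $C$ nor $C_0$ depends on $C_1$. We choose $C_1=2CC_0M$. It also bounds $w^\La$ in $H^3$. Finally, $\norm{w^\La(t)-w^\La(0)}_{L^2}\les t$, so by interpolation $w^\La$ stays in a fixed compact subset of the interior of $K_2$ if $T$ is small. By continuity, $u$ exists and is controlled on an interval $[0,T]$ depending only on $K$ and $M$, and it satisfies \eqref{en1} and \eqref{en2} there.\\

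\noindent{\bf Step 2. Existence and continuous dependence.} Let $\mathcal E$ be the set of data in $\DD(K_1,M)$ with compact Fourier support. Its closure in $\HH^s$ contains $\DD(K,M)$. If $\eta_0$ is small, the segment joining two points of $\mathcal E$ at distance at most $2\eta_0$ lies in $\DD(K_2,M)$. We apply Step 1 with $K_2$ in place of $K$, and differentiate the solution along the segment. Then \eqref{en2} gives \eqref{lip}.

Consider a sequence in $\mathcal E$ which is Cauchy in $\HH^s$. The solutions are Cauchy in $C([0,T];\HH^{1/4})$ by \eqref{lip}. Their high frequency tails are uniformly small in $C([0,T];\HH^s)$ by \eqref{en1} with $r=s$. Hence they are Cauchy in $C([0,T];\HH^s)$, and the solution map extends continuously to the closure of $\mathcal E$. The equation, which holds in $C([0,T];H^{s-1})$, passes to the limit, and so do the estimates. For data in $H^\infty$, the solutions with data $P_{\leq\La}u[0]$ are bounded in $\HH^3$ by \eqref{en2}, so the limit is smooth. This proves (1) and (3).\\

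\noindent{\bf Step 3. Uniqueness.} We use an argument from the theory of Lipschitz semigroups, see \cite{Br}. Let $u[\cdot]\in C([0,T'];\HH^s)$ be any solution. Its trajectory is compact, so a neighborhood of it lies in some $\DD(K',M')$. Let $\Phi_t$, $0\leq t\leq T''$, be the flow given by Step 2 on that set. The identity $\Phi_t=\Phi_{t-h}\Phi_h$ holds for small $h$ near the trajectory, since it holds for smooth data.

Fix $t\leq\min(T',T'')$ and let $\Psi(\tau)=\Phi_{t-\tau}u[\tau]$, which is continuous on $[0,t]$. By \eqref{lip}, as $h\to0^+$,
$$\norm{\Psi(\tau+h)-\Psi(\tau)}_{\HH^{1/4}}\leq C\norm{u[\tau+h]-\Phi_hu[\tau]}_{\HH^{1/4}}=o(h).$$
Indeed, by the equation, both curves on the right are $C^1$ in $h$ with values in $\HH^{s-1}\subset\HH^{1/4}$, and they have the same value and derivative at $h=0$. Hence $\Psi$ is constant, and $u[t]=\Phi_tu[0]$. Iterating in time, we obtain (2), and Theorem \ref{mainth} is proved.

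\subsection{Proof of Theorem \ref{converse}}

Let \eqref{null} fail at $p=0$ for the index $l$ and the covector $\bar\xi$. We set the other components of $u$ to zero, so that we may assume $m=1$. After a linear change of coordinates preserving $t$, we may also assume $g(0)={\bf m}$ and $\bar\xi=(-1,1,0,\dots)$.

For small $p$, let $\xi(p)=(-c(p),1,0,\dots)$ be the null covector of $g(p)$ close to $\bar\xi$. Let $p(U)$ solve $p'=\xi(p)$, $p(0)=0$, and write $c(U)=c(p(U))$. Differentiating the relation $g(\xi,\xi)=0$ gives
$$2c'(0)=G^{\al\bt\ga}\bar\xi_\al\bar\xi_\bt\bar\xi_\ga\neq0.$$
If $U(t,x_1)$ solves $\pr_tU+c(U)\pr_1U=0$, then $\pr_\al(p_\bt(U))=\xi_\al\xi_\bt\pr_1U$. Hence $p(U)=\pr\bar u$ for a solution $\bar u$ of \eqref{eq}.

Fix $0\neq\varphi\in C_c^\infty(-1,1)$ and a large $L$. For small $h>0$, take
$$U(0,x_1)=Lh\,\varphi'(x_1/h),\qquad\bar u(0,x)=Lh^2\varphi(x_1/h).$$
Then $\pr_1U=\pr_1^2\bar u$ blows up at a time $t_*\leq C/L$ along a characteristic $x_1=t+O(h)$. From here on, constants may depend on $L$.

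Before $t_*$, we have $g(\pr\bar u)={\bf m}+O(h)$. Write $x=(x_1,x'')$. The backward cones of speed $1+Ch$ with vertex on the characteristic and on $\{x''=0\}$ are then domains of determinacy for $\bar u$. Their bases meet the support $\{|x_1|\leq h\}$ of the data only where $|x''|\leq C'\sqrt h$. By local uniqueness, the smooth solution with data $\chi(|x''|/(C'\sqrt h))\,\bar u[0]$ agrees with $\bar u$ in these cones, so its lifespan is at most $t_*$. These data have norm
$$O\big(h^{\frac32+\frac{n-1}4-s}\big)=O(h^{s_n-s})$$
in $\HH^s$. Letting $L\to\infty$, with $h$ small enough in terms of $L$, we obtain Theorem \ref{converse}.

\section{Proof of Proposition \ref{prop:energy} (the energy estimate)}\label{sec:energy}

In this section and the next, $I=[0,T]$, and implicit constants depend only on the equation, $K$, $M$, $s$ and $r$. We write $O_{p,q}(b)$ for a function of norm $\les b$ in $L^pL^q$.

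\subsection{Bounds for the coefficients}

For $\mu\geq2$, \eqref{H1} gives
$$\norm{w_\mu}^2_{\infty,\infty}\leq\norm{w_\mu(0)}^2_{L^\infty}+2\norm{w_\mu}_{2,\infty}\norm{\pr_tw_\mu}_{2,\infty}\les\mu^{-1/2}.$$
It follows that $|w(t,x)-w(t',x)|\les|t-t'|^{1/2}\mu^\ep+\mu^{-1/4}$ for every $\mu$. Hence
\begin{equation}\label{holder}
\norm{w}_{C^{1/4}(I\times\R^n)}\les1.
\end{equation}
Let $c=c(w)$ be a smooth function of $w$, and let $\Pi_\mu$ be $P_\mu$ or $\mu^{-1}\pr_jP_\mu$. By \eqref{holder} and \eqref{H1}, $[\Pi_\mu,c]\pr w_\nu$ is $O_{2,\infty}(\mu^{-1/4}\nu^\ep)$. For $\nu>8\mu$ it is $O_{2,\infty}(\nu^{\ep-1/4})$, since only the frequencies of $c$ comparable to $\nu$ contribute. Summing in $\nu$, we get
\begin{equation}\label{comm}
\norm{[\Pi_\mu,c]\pr w}_{2,\infty}\les\mu^{\ep-1/4}.
\end{equation}
Together with \eqref{H1} and \eqref{eq}, this implies that on $I$
\begin{equation}\label{coef}
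\norm{\pr c_\mu}_{2,\infty}+\mu\norm{c_\mu}_{2,\infty}+\mu^2\norm{u_\mu}_{2,\infty}\les\mu^\ep,\qquad\norm{\square_gu_\mu}_{2,\infty}\les\mu^{\ep-1/4}.
\end{equation}

\subsection{The frequency localized equations}

We treat two cases in parallel.
\begin{itemize}
\item[(N)] $v=u$, and $r\in[s,3]$.
\item[(L)] $r=1/4$, and $v$ solves the linearized equation
$$\square_gv=-B^\ga\pr_\ga v-B'v+F'(w)(v,\pr v),$$
where $B^\ga$ and $B'$ are the matrices with columns $G_l^{\al\bt\ga}\pr_\al\pr_\bt u$ and $(\pr g^{\al\bt}/\pr u^l)\pr_\al\pr_\bt u$.
\end{itemize}
Case (N) does not use case (L). In case (L) we may therefore assume that $\norm{w}_{L^\infty H^s}\les1$. With \eqref{comm}, this gives
\begin{equation}\label{B}
\norm{(B_\mu,B'_\mu)}_{2,\infty}\les\mu^\ep,\qquad\norm{(B_\mu,B'_\mu)}_{\infty,2}\les\mu^{1-s}.
\end{equation}

Let $V=(v,\pr v)$, which we may assume to be nonzero. We use the frequency envelope, in the sense of Tao \cite{Tao},
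$$e_\la=\la^{-r}\sum_\nu\rat{\la}{\nu}^{-\ka}\nu^r\norm{V_\nu}_{\infty,2}.$$
It satisfies
\begin{equation}\label{env}
\norm{V_\la}_{\infty,2}\leq e_\la,\qquad e_\nu\leq(\la/\nu)^r\rat{\la}{\nu}^\ka e_\la,\qquad\norm{V}_{L^\infty H^{r-\ka}}\les\la^{r+\ka}e_\la.
\end{equation}

We have $\square_gv_\la=\sum_{\mu,\nu}\CC_{\la\mu\nu}+P_\la\square_gv$, where
\begin{equation}\label{C}
\CC_{\la\mu\nu}=[\go^{\al j}_\mu,P_\la]\pr_\al\pr_jv_\nu=\int_{\R^n}k_\la(y)\,(\go^{\al j}_\mu-\tau_y\go^{\al j}_\mu)\,\tau_y\pr_\al\pr_jv_\nu\,dy
\end{equation}
and $k_\la$ is the kernel of $P_\la$. This term vanishes unless $\nu\les\max(\la,\mu)$. By \eqref{coef}, its $L^2L^2$ norm is $\les\mu^\ep\nu e_\nu/\max(\la,\mu)$. Thus
\begin{equation}\label{CL2}
\sum_\mu\norm{\CC_{\la\mu\nu}}_{2,2}\les\min(1,\nu/\la)\max(\la,\nu)^\ep e_\nu.
\end{equation}

\begin{lemma}\label{lemma:eq}
In case (N), we have
\begin{equation}\label{eqN}
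\square_gv_\la=\sum_{\mu,\ \nu\geq\la/8}\CC_{\la\mu\nu}-\sum_{\mu<\la/8,\ \rat{\la}{\nu}\leq4}P_\la\big(G_l^{\al\bt\ga}\pr_\al\pr_\bt u_\mu\,\pr_\ga v^l_\nu\big)+O_{2,2}(e_\la).
\end{equation}
In case (L), we have
\begin{gather}
\square_gv_\la=\sum_{\mu,\nu}\CC_{\la\mu\nu}-\sum_{\mu,\nu}P_\la(B^\ga_\mu\pr_\ga v_\nu)+O_{2,2}(e_\la),\label{eqL}\\
\norm{B^\ga_\mu\pr_\ga v_\nu}_{2,2}\les\mu^{3\ep}(\nu/\mu)^{s-1}e_\nu\quad\textrm{for }\nu\leq\mu.\label{highlow}
\end{gather}
In both cases,
\begin{equation}\label{crude}
\norm{\square_gv_\la}_{2,2}\les\la^{2\ep}e_\la.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Case (N).} Bony's paralinearization theorem, see \cite[Chapter 2]{BCD}, states that $c(w)-c(0)-T_{c'(w)}w$ is bounded in $H^{r'+1/4}$ by $C(\norm{w}_{C^{1/4}})\norm{w}_{H^{r'}}$ for $r'>0$. We take $r'=r-\ka$. With \eqref{holder} and \eqref{env}, we get
\begin{equation}\label{bony}
P_\nu(c(w)-c(0))=c'(w)w_\nu+O_{\infty,2}(\nu^{-1/8}e_\nu).
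\end{equation}
In particular $P_\la F=O_{2,2}(e_\la)$. The commutators with $\nu<\la/8$ add up, after exchanging the names of $\mu$ and $\nu$, to
$$-\sum_{\mu<\la/8,\ \rat{\la}{\nu}\leq4}P_\la(g^{\al\bt}_\nu\pr_\al\pr_\bt u_\mu).$$
In this sum $g_\nu^{\al\bt}=G_l^{\al\bt\ga}\pr_\ga u^l_\nu+O_{\infty,2}(\la^{-1/8}e_\la)$ by \eqref{bony}. With \eqref{H1}, this proves \eqref{eqN}. Then \eqref{crude} follows from \eqref{CL2}, \eqref{H1} and \eqref{env}.

\emph{Case (L).} By \eqref{coef}, \eqref{B} and the Bernstein inequality, the $L^2L^2$ norm of $P_\la(-B'v_\nu+F'(w)V_\nu)$ is $\les e_\nu$ if $\nu\geq\la/8$, and $\les(\la^{1-s}\nu^{1/2}+\la^{\ep-1})e_\nu$ otherwise. Since $s>3/2$, the sum over $\nu$ is $\les e_\la$. This proves \eqref{eqL}.

Let $Z=\sup_\la\la^{-2\ep}e_\la^{-1}\norm{\square_gv_\la}_{2,2}$, which is finite because $v$ is smooth. By \eqref{H2}, we have $\norm{\pr v_\nu}_{2,\infty}\les(1+Z)\nu^{s-1+3\ep}e_\nu$. For $\nu\leq\mu$, the two bounds in \eqref{B} then give
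\begin{align*}
\norm{B^\ga_\mu\pr_\ga v_\nu}_{2,2}&\les\min\big(\mu^\ep,(1+Z)\mu^{3\ep}(\nu/\mu)^{s-1}\big)e_\nu\\
&\leq(1+Z)^{1/2}\mu^{2\ep}(\nu/\mu)^{1/3}e_\nu.
\end{align*}
We use this in \eqref{eqL} when $\nu<\la/8$, in which case $\mu\simeq\la$. When $\nu\geq\la/8$, we have $\mu\les\nu$, and we use the first bound in \eqref{B}. Summing with \eqref{CL2} and \eqref{env}, we obtain $Z\les(1+Z)^{1/2}$. This proves \eqref{crude} and \eqref{highlow}.
\end{proof}

\subsection{The key lemma}

We now work on $\R^{1+n}$. We extend the coefficients $c(w)$, including $g$, by their values at $t=0$ for $t<0$ and by their values at $t=T$ for $t>T$. They are then bounded in $C^{1/4}(\R^{1+n})$. Expressions containing $u_\mu$ or $v_\nu$, such as $\pr v_\nu$ or $\square_gv_\nu$, are computed on $I$ and then extended by zero.

Let $\zeta$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For a large constant $C_2$, we set
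$$\zeta_\la(t)=\zeta(\la t)\zeta(\la(T-t)),\qquad S_\la=\chi\big(|D_t|/(C_2\la)\big),$$
$$\tu_\mu=S_\mu(\zeta_\mu u_\mu),\qquad\tv_\nu=S_\nu(\zeta_\nu v_\nu).$$
These functions have space-time frequencies $O(\mu)$ and $O(\nu)$. Hence $\mu^{-1}\pr\tu_\mu$ is an average of translates of $\tu_\mu$ against a Schwartz kernel at scale $\mu^{-1}$, and similarly for $\tv_\nu$. Clearly
\begin{equation}\label{size}
\begin{gathered}
\norm{\tu_\mu}_{1,\infty}+\norm{\tu_\mu}_{2,\infty}\les\mu^{\ep-2},\qquad\norm{\tu_\mu}_{\infty,\infty}\les\mu^{-5/4},\\
\norm{\tv_\nu}_{\infty,2}+T^{-1/2}\norm{\tv_\nu}_{2,2}\les\nu^{-1}e_\nu.
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:time}
If $C_2$ is large enough, then
\begin{align*}
\norm{\square_g\tu_\mu}_{1,\infty}+\norm{\pr^2\tu_\mu-\pr^2u_\mu}_{1,\infty}&\les\mu^{\ep-1/4},\\
\nu^{-1}\norm{\square_g\tv_\nu}_{2,2}+\norm{\pr\tv_\nu-\pr v_\nu}_{2,2}+\nu\norm{\tv_\nu-v_\nu}_{2,2}&\les\nu^{-1/4}e_\nu.
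\end{align*}
The last bound also holds for $\norm{\pr\tv_\nu-\pr(\zeta_\nu v_\nu)}_{2,2}$.
\end{lemma}

The proof is given in Appendix \ref{app:time}. We next introduce the seminorm in which source terms are measured. Let $\norm{a}$ denote the norm of $a$ in $C^{1/8}(\R^{1+n})$.

\begin{definition}
For $H\in L^1L^2$, let
$$[H]_\la=\sup\frac{\left|\int_{\R^{1+n}}a\,H\,\la'\tau_y\tv^l_{\la'}\right|}{\norm{a}\,e_{\la'}\,\big(\rat{\la}{\la'}\jp{\la y}\big)^\ka},$$
where the supremum is over all scalar functions $a\neq0$, all $\la'$ and $l$, and all $y\in\R^{1+n}$.
\end{definition}

It follows from the definition that
\begin{equation}\label{props}
\begin{gathered}
{[H]_\la}\les\norm{H}_{1,2},\qquad[aH]_\la\les\norm{a}[H]_\la,\qquad[\tau_yH]_\la\leq\jp{\la y}^\ka[H]_\la,\\
[P_\la H]_\la\les[H]_\la,\qquad[H]_\la\leq\rat{\la}{\nu}^{2\ka}[H]_\nu.
\end{gathered}
\end{equation}
Let $\PP_{\la'}$ be the operator $\phi\mapsto\pr_\al(g^{\al\bt}_{\leq\la'}\pr_\bt\phi)$, and define
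\begin{equation}\label{defA}
A=\sup_{\la,\la',y}\frac{[\PP_{\la'}\tau_y\tv_\la]_\la}{e_\la\rat{\la}{\la'}^2\jp{\la y}^2}.
\end{equation}
This number is finite. Indeed $g$ is Lipschitz, the norms of $\tv_\la$ decay faster than any power of $\la$, and $e_\la$ is bounded below by a multiple of a power of $\la$. Finally, consider the null forms
$$Q_0(f,\phi)=g^{\al\bt}\pr_\al f\pr_\bt\phi,\qquad Q_{\al\bt}(f,\phi)=\pr_\al f\pr_\bt\phi-\pr_\bt f\pr_\al\phi,$$
and for $y_1,y_2\in\R^{1+n}$ let
$$R_0=(1+\mu/\nu)(1+\mu|y_1|+\nu|y_2|).$$

\begin{lemma}[Key lemma]\label{lemma:key}
There is an absolute constant $0<c_0\leq\ka$, independent of $\ep\in(0,\ka)$, with the following property. Let $f$ be a component of $\mu\tau_{y_1}\tu_\mu$, let $\phi$ be a component of $\tau_{y_2}\tv_\nu$, and let $Q$ be $Q_0$ or $Q_{\al\bt}$. Then
$$[Q(f,\phi)]_\nu\les(1+A)\mu^{\ep-c_0}R_0^\ka e_\nu.$$
\end{lemma}

The proof is postponed to section \ref{sec:key}. We now fix
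\begin{equation}\label{fixep}
\ep=\frac{c_0}8,\qquad\textrm{and we set}\qquad b_\mu=T^{1/4}(1+A)^{1/2}\mu^{-3\ep}.
\end{equation}
Note that $\sum_\mu b_\mu\les b_1$ and $T^{1/2}\leq b_1$. The null condition enters through the following corollary.

\begin{corollary}\label{cor:null}
Let $(X,Y)$ be one of the following pairs of functions on $I\times\R^n$, extended by zero:
\begin{itemize}
\item[(a)] $(\pr_\rho\go^{\al j}_\mu,\ \nu^{-1}\pr_j\pr_\al v_\nu)$,
\item[(b)] $(\mu^{-1}\pr_j\pr_\rho\go^{\al j}_\mu,\ \pr_\al v_\nu)$,
\item[(c)] $(\pr_\al g^{\al\bt}_\mu,\ \pr_\bt v_\nu)$,
\item[(d)] $(B^\ga_\mu,\ \pr_\ga v_\nu)$ or $(G_l^{\al\bt\ga}\pr_\al\pr_\bt u_\mu,\ \pr_\ga v_\nu^l)$,
\item[(e)] $(\mu\go^{\al j}_\mu,\ \nu^{-1}\pr_j\pr_\al v_\nu)$ with $\mu\geq2$.
\end{itemize}
Then, with summation over repeated indices,
$$[\tau_{y_1}X\,\tau_{y_2}Y]_\nu\les b_\mu R_0^\ka e_\nu.$$
The same is true with $\zeta_\nu v_\nu$ in place of $v_\nu$.
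\end{corollary}

\begin{proof}
Case (e) follows from (a), since $\mu\go_\mu$ is a sum of spatial averages of translates of the $\pr_i\go_\mu$ at scale $\mu^{-1}$. In the other cases, the product is $O_{1,2}(T^{1/2}\mu^\ep e_\nu)$. Taking a geometric mean, we see that it suffices to prove the bound $(1+A)\mu^{\ep-c_0}R_0^\ka e_\nu$.

We have $\pr_\rho g^{\al\bt}=G_l^{\al\bt\ga}\pr_\rho\pr_\ga u^l+c(w)$ for a smooth function $c$. By \eqref{holder}, \eqref{comm} and Lemma \ref{lemma:time}, we may replace $X$ by $G(w)$ times derivatives of $\tu_\mu$. We then replace $v_\nu$ by $\tv_\nu$ in $Y$, and $\tau_{y_1}G(w)$ by $G(w)$. The total error in $L^1L^2$ is
$$\les\mu^\ep\big(\mu^{-1/4}+\nu^{-1/4}+\min(1,|y_1|^{1/4})\big)e_\nu\les\mu^{\ep-\ka}R_0^\ka e_\nu.$$
After relabelling the indices, what remains is a sum of terms
\begin{equation}\label{cubic}
\mu^{-1}\Gamma^{\al\bt\ga}\pr_\al\pr_\bt f\,\pr_\ga\phi\qquad\textrm{or}\qquad\nu^{-1}\Gamma^{\al\bt\ga}\pr_\al f\,\pr_\bt\pr_\ga\phi.
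\end{equation}
Here $f$ is a component of $\mu\tau_{y_1}\tu_\mu$ or of $\tau_{y_1}\pr_\rho\tu_\mu$, $\phi$ is a component of $\tau_{y_2}\tv_\nu$, and $\Gamma(w)$ has the same cubic form as one of the $G_l(w)$.

Divide this cubic form by $g(\xi,\xi)$, as a polynomial in $\xi_0$. The remainder has degree at most one in $\xi_0$. By \eqref{hyp} and \eqref{null}, it vanishes at two values of $\xi_0$ for each $\uxi\neq0$, so it is zero. Thus there is a vector $\ell(w)$, smooth in $w$, such that $\Gamma^{\al\bt\ga}-g^{\al\ga}\ell^\bt$ has zero symmetric part.

The contribution of $g^{\al\ga}\ell^\bt$ to \eqref{cubic} is a combination of forms $Q_0$. The other contribution is a combination of forms $Q_{\al\bt}$, because permuting the three indices in a monomial of \eqref{cubic} changes it by such forms. The coefficients are smooth functions of $w$, and the arguments are $(\mu^{-1}\pr f,\phi)$ or $(f,\nu^{-1}\pr\phi)$. These are averages of translates of $\mu\tu_\mu$ and $\tv_\nu$. We conclude by Lemma \ref{lemma:key} and \eqref{props}.
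\end{proof}

\subsection{The bound for $A$}

We first show that
\begin{equation}\label{source}
[\square_gv_\la]_\la\les b_1e_\la.
\end{equation}
In \eqref{C}, we use the fundamental theorem of calculus and (a) if $\mu\leq\la$, and we use (e) if $\mu>\la$. Let $L=\max(\la,\mu)$, and recall that $\nu\les L$. Using also \eqref{props}, we get
$$[\CC_{\la\mu\nu}]_\la\les b_\mu\frac\nu L\Big(\frac{L^2}{\la\nu}\Big)^\ka\rat{\la}{\nu}^{2\ka}e_\nu\les b_\mu\min(1,\nu/\la)\rat{\la}{\nu}^{3\ka}e_\nu.$$
By \eqref{env}, the commutators in \eqref{eqN} and \eqref{eqL} contribute $O(b_1e_\la)$. By (d), so do the second sum in \eqref{eqN} and the terms with $\nu\geq\la/8$ of the second sum in \eqref{eqL}. In the remaining terms of \eqref{eqL}, we have $\nu<\la/8$ and $\mu\simeq\la$. Then (d) and \eqref{highlow} give
\begin{align*}
[P_\la(B^\ga_\mu\pr_\ga v_\nu)]_\la&\les b_1\min\big(\la^{-3\ep}(\la/\nu)^{3\ka},\ \la^{3\ep}(\nu/\la)^{s-1}\big)e_\nu\\
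&\leq b_1(\nu/\la)^{1/3}e_\nu.
\end{align*}
These terms add up to $O(b_1e_\la)$, since $r+\ka<1/3$. The remainders are $O_{1,2}(T^{1/2}e_\la)$, and \eqref{source} follows.

Let $\bar g=g_{\leq\la'}$. We estimate $(\square_g-\square_{\bar g})v_\la$ by (e) and $\pr_\al\bar g^{\al\bt}\pr_\bt v_\la$ by (c). With \eqref{source}, this gives
\begin{equation}\label{source2}
[\square_{\bar g}v_\la]_\la+[\PP_{\la'}v_\la]_\la\les b_1\rat{\la}{\la'}e_\la.
\end{equation}
Now let $k=\zeta_\la v_\la$. We have
\begin{equation}\label{transl}
\PP_{\la'}\tau_yk=\tau_y\square_{\bar g}k+\tau_y\big((\tau_{-y}\bar g-\bar g)^{\al\bt}\pr_\al\pr_\bt k\big)+\pr_\al\bar g^{\al\bt}\,\tau_y\pr_\bt k.
\end{equation}

For the first term, note that $\pr^2k-\pr^2v_\la$ is supported in a set of times of measure at most $2/\la$. It is therefore $O_{1,2}(e_\la)$, where we use \eqref{crude} to estimate $\pr_t^2v_\la$. So \eqref{source2} applies.

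For the second term, let $z\in I\times\R^n$. We write $\bar g(z+y)-\bar g(z)$ as the integral of $\pr\bar g$ along a spatial segment followed by a segment in the time direction. Since $\pr_t\bar g=0$ outside $I$, this involves only translates of $1_I\pr\bar g$ by vectors of length at most $|y|$. By (a), the term has seminorm $\les b_1\rat{\la}{\la'}^{2\ka}\jp{\la y}^{1+2\ka}e_\la$.

The part of the third term in $I$ is estimated by (c). Outside $I$ we have $|\pr\bar g|\les(\la')^{3/4}$, and $\tau_yk$ is supported in a set of times of measure at most $|y|$. That part is thus $O_{1,2}(\la'|y|e_\la)$.

Altogether, $[\PP_{\la'}\tau_yk]_\la\les(1+b_1)\rat{\la}{\la'}^2\jp{\la y}^2e_\la$. Since $\tv_\la$ is an average of translates of $k$ at scale $\la^{-1}$, we obtain $A\les1+b_1\les(1+A)^{1/2}$. Therefore
\begin{equation}\label{Abound}
A\les1,\qquad b_1\les T^{1/4}.
\end{equation}

\subsection{The energy identity}

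Let $\la_0$ be a large dyadic constant, and let $\la'=\la_0\la$, $\bar g=g_{\leq\la'}$ and $X^\rho=-g^{0\rho}_{\leq\la_0}$. We set
$$\Theta^\al_\rho=\bar g^{\al\bt}\pr_\bt v_\la\cdot\pr_\rho v_\la-\frac12\delta^\al_\rho\,\bar g^{\bt\ga}\pr_\bt v_\la\cdot\pr_\ga v_\la,\qquad E(t)=-\int_{\R^n}\Theta^0_\rho X^\rho\,dx.$$
By \eqref{holder}, the density of $E$ is
$$\frac12\big(|g^{0\rho}\pr_\rho v_\la|^2+h^{ij}\pr_iv_\la\cdot\pr_jv_\la\big)+O(\la_0^{-1/4}|\pr v_\la|^2).$$
We fix $\la_0$ such that $E\simeq\norm{\pr v_\la}_{L^2}^2$. On $I$, we have $\norm{\pr X}_{2,\infty}\les1$, $|\pr_jX|\les1$, and
$$\pr_\al\Theta^\al_\rho=\PP_{\la'}v_\la\cdot\pr_\rho v_\la-\frac12\pr_\rho\go^{\al j}_{\leq\la'}\,\pr_\al v_\la\cdot\pr_jv_\la.$$
Integrating by parts in $x^j$ in the last term, we find
\begin{equation}\label{flux}
E(T)-E(0)=-\int_{I\times\R^n}X^\rho\big(H\cdot\pr_\rho v_\la+H_\rho\cdot\la v_\la\big)+O(T^{1/2}e_\la^2),
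\end{equation}
where
$$H=\PP_{\la'}v_\la,\qquad H_\rho=\frac1{2\la}\pr_j\big(\pr_\rho\go^{\al j}_{\leq\la'}\pr_\al v_\la\big).$$
Both are $O_{2,2}(\la^{2\ep}e_\la)$, by \eqref{coef} and \eqref{crude}. By \eqref{source2}, (a), (b) and \eqref{Abound}, we also have $[H]_\la+[H_\rho]_\la\les T^{1/4}e_\la$.

By Lemma \ref{lemma:time} and \eqref{size}, $(\pr v_\la,\la v_\la)$ differs from $(\pr\tv_\la,\la\tv_\la)$ in $L^2L^2$ by at most a constant times
$$\min(\la^{-1/4},T^{1/2})e_\la\leq T^{1/4}\la^{-1/8}e_\la.$$
We make this substitution in \eqref{flux}, and use the definition of $[\cdot]_\la$ with $a=X^\rho$. This gives $|E(T)-E(0)|\les T^{1/4}e_\la^2$.

The whole argument applies on every interval $[0,t]\subset I$, on which the envelope is at most $e_\la$. Also, $\norm{v_\la(t)-v_\la(0)}_{L^2}\leq Te_\la$. Hence $x_\la=\la^r\norm{V_\la}_{\infty,2}$ satisfies
$$x_\la\les\la^r\norm{V_\la(0)}_{L^2}+T^{1/8}\sum_\nu\rat{\la}{\nu}^{-\ka}x_\nu.$$
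We multiply by $\rat{\mu}{\la}^{-\ka/2}$ and sum over $\la$. For $T\leq T_0$ small, the last term is absorbed, and we get
$$x_\mu\les\sum_\la\rat{\mu}{\la}^{-\ka/2}\la^r\norm{V_\la(0)}_{L^2}.$$
In case (N), this is \eqref{en1}. Taking the $\ell^2$ norm in both cases gives \eqref{en2}, and Proposition \ref{prop:energy} is proved.

\section{Proof of Lemma \ref{lemma:key} (bound for the null forms)}\label{sec:key}

Let $\norm{a}\leq1$, and let $\psi$ be a component of $\la\tau_{y_3}\tv_\la$. We set
$$R=R_0\rat{\nu}{\la}\jp{\nu y_3},\qquad J(H)=\frac1{e_\nu e_\la}\left|\int_{\R^{1+n}}a\,H\,\psi\right|.$$
Note that $\nu^{-1},\la^{-1}\leq R\mu^{-1}$. By \eqref{size},
\begin{equation}\label{sizes}
\begin{gathered}
\norm{f}_{1,\infty}+\norm{f}_{2,\infty}\les\mu^{\ep-1},\qquad\norm{f}\les\mu^{1/8}\norm{f}_{\infty,\infty}\les\mu^{-1/8},\\
\norm{\phi}_{\infty,2}+\norm{\phi}_{2,2}\les\nu^{-1}e_\nu,\qquad\norm{\psi}_{\infty,2}\les e_\la.
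\end{gathered}
\end{equation}
Each derivative of $f$, $\phi$, $\psi$ costs a factor $\mu$, $\nu$, $\la$ respectively. In particular,
\begin{equation}\label{trivial}
J(Q(f,\phi))\les\mu^\ep.
\end{equation}
We will show that, for an absolute constant $N\geq1$ and all $0<\theta\leq1$,
\begin{equation}\label{goal}
J(Q(f,\phi))\les(1+A)R^N\mu^\ep\big(\theta+\theta^{-N}\mu^{-1/8}\big).
\end{equation}
This is enough. Indeed, choose $\theta=\mu^{-1/(8N+8)}$, and take the geometric mean of \eqref{goal} and \eqref{trivial} with weights $\ka/N$ and $1-\ka/N$. We get $J(Q(f,\phi))\les(1+A)R^\ka\mu^{\ep-c_0}$ with $c_0=\ka/(8N(N+1))$, which is the lemma.

Below, $N$ may increase from line to line. We may assume $\mu,\nu,\la\geq16$, since otherwise $R\gtrsim\mu$ and \eqref{goal} follows from \eqref{trivial}.

\subsection{The null form $Q_0$}

We prove that
\begin{equation}\label{Q0}
J(Q_0(f,\phi))+J\Big(\frac\nu\mu\,\phi\,\square_gf\Big)+J\Big(\frac\mu\nu\,f\,\square_g\phi\Big)\les(1+A)R^N\mu^{\ep-1/8}.
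\end{equation}
Since $|\tau_yg-g|\les|y|^{1/4}$, Lemma \ref{lemma:time} gives
\begin{equation}\label{boxes}
\norm{\square_gf}_{1,\infty}\les R\mu^{3/4+\ep},\qquad\norm{\square_g\phi}_{2,2}\les R\nu^{3/4}e_\nu.
\end{equation}
With \eqref{sizes}, this bounds the last two terms of \eqref{Q0}.

For the first term, let $\bar g=g_{\leq\nu}$ and $\PP=\PP_\nu$, and let $\bar a$ be a space-time mollification of $a$ at scale $\mu^{-1}$. Then
$$|g-\bar g|\les\nu^{-1/4},\qquad|a-\bar a|\les\mu^{-1/8},\qquad|\pr\bar a|\les\mu^{7/8},\qquad\norm{\bar a}\les1.$$
We may thus replace $a$ and $g$ by $\bar a$ and $\bar g$, with an error $O(R\mu^{\ep-1/8})$. We use the identity $2\bar g^{\al\bt}\pr_\al f\pr_\bt\phi=\PP(f\phi)-f\PP\phi-\phi\PP f$ and integrate by parts:
\begin{align*}
2\int\bar a\,\bar g^{\al\bt}\pr_\al f\pr_\bt\phi\,\psi={}&\int\bar af\,(\phi\,\PP\psi-\psi\,\PP\phi)-\int\bar a\,\phi\psi\,\PP f\\
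&-\int\pr_\al\bar a\,\bar g^{\al\bt}\big(\psi\,\pr_\bt(f\phi)-f\phi\,\pr_\bt\psi\big).
\end{align*}
By \eqref{sizes}, the third integral on the right is
$$\les\mu^{7/8}\mu^{\ep-1}\frac{\mu+\nu+\la}\nu\,e_\nu e_\la\les R\mu^{\ep-1/8}e_\nu e_\la.$$
For the second, we use $\norm{\pr_t\bar g}_{2,\infty}\les\nu^\ep$, $|\pr_j\bar g|\les\nu^{3/4}$ and \eqref{boxes}. They give $\norm{\PP f}_{1,\infty}\les R\mu^{3/4+\ep}+\nu^{3/4}\mu^\ep$, so this integral is $\les R^2\mu^{\ep-1/4}e_\nu e_\la$.

The first integral consists of two expressions of the kind measured by $A$, with the weight $\bar af$. By \eqref{defA} and \eqref{sizes}, it is
$$\les\norm{\bar af}\,AR^Ne_\nu e_\la\les\mu^{-1/8}AR^Ne_\nu e_\la.$$
This proves \eqref{Q0}, and hence \eqref{goal} for $Q=Q_0$.

\subsection{Division of symbols}

We write the space-time frequencies of $f$ and $\phi$ as $\mu\eta$ and $\nu\xi$. Then $\eta$ and $\xi$ lie in a fixed compact set, on which $1/2\leq|\ueta|,|\uxi|\leq2$. For a symbol $q(g,\eta,\xi)$, let $\Op(q)(f,\phi)$ be the function whose value at $z$ is that of the bilinear Fourier multiplier with symbol $-\mu\nu\,q(g(z),\eta,\xi)$. The symbol
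$$q_{\al\bt}=\eta_\al\xi_\bt-\eta_\bt\xi_\al$$
gives $Q_{\al\bt}$. The symbols
\begin{equation}\label{gens}
g(\eta,\xi),\qquad g(\eta,\eta),\qquad g(\xi,\xi)
\end{equation}
give the three expressions in \eqref{Q0}.

Let $q'(g,\eta,\xi)$ be smooth for $\ueta,\uxi\neq0$ and for $g$ near $g(K)$ with $g^{00}=-1$. We cut it off to a neighborhood of the above compact set and apply Fourier inversion in $(\eta,\xi)$:
\begin{equation}\label{sep}
\Op(q'q)(f,\phi)=\iint k(g(\cdot),y,y')\,\Op(q)(\tau_{y/\mu}f,\tau_{y'/\nu}\phi)\,dy\,dy'.
\end{equation}
Since $g$ is bounded in $C^{1/4}$ and $2(n+1)\leq8$, we have for every integer $N'\geq0$
\begin{equation}\label{moments}
\iint\norm{k(g(\cdot),y,y')}\,(1+|y|+|y'|)^{N'}dy\,dy'\les\norm{q'}_{C^{N'+10}}.
\end{equation}
We absorb $k(g(\cdot),y,y')$ into the weight $a$. The translations multiply $R$ by at most $1+|y|+|y'|$. Therefore a bound for $J(\Op(q)(f,\phi))$ with growth $R^{N'}$, valid for all weights and translations, implies the same bound for $q'q$, multiplied by $\norm{q'}_{C^{N'+10}}$.

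We write $q\equiv0$ if $q$ is a combination of the symbols \eqref{gens} with smooth coefficients. Let $\xi^\al=g^{\al\bt}\xi_\bt$. By \eqref{hyp}, we have $g(\eta,\xi)=-\eta^0\xi^0+h(\ueta,\uxi)$. Hence
\begin{equation}\label{D}
D:=h(\ueta,\ueta)h(\uxi,\uxi)-h(\ueta,\uxi)^2\equiv0,\qquad D\simeq|\ueta\wedge\uxi|^2.
\end{equation}
Moreover, $\xi^0q_{0j}+\xi^iq_{ij}=g(\eta,\xi)\xi_j-g(\xi,\xi)\eta_j\equiv0$ and $(\xi^0)^2\equiv h(\uxi,\uxi)$. It follows that
$$q_{0j}\equiv-\frac{\xi^0\xi^i}{h(\uxi,\uxi)}\,q_{ij}.$$
In view of \eqref{Q0}, \eqref{sep} and \eqref{moments}, it remains to prove \eqref{goal} for $Q=Q_{ij}$.

Let $\chi_\theta=\chi(|\ueta\wedge\uxi|/\theta)$. We write
$$(1-\chi_\theta)q_{ij}=\frac{(1-\chi_\theta)q_{ij}}{D}\,D.$$
The derivatives of order $d$ of the quotient are $O(\theta^{-2-2d})$. By \eqref{D}, \eqref{Q0}, \eqref{sep} and \eqref{moments}, we obtain
\begin{equation}\label{large}
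J\big(\Op((1-\chi_\theta)q_{ij})(f,\phi)\big)\les(1+A)R^N\theta^{-N}\mu^{\ep-1/8}.
\end{equation}

\subsection{Small angles}

The symbol $\chi_\theta q_{ij}$ depends only on $(\ueta,\uxi)$, so we may argue at fixed time. Take a smooth partition of unity $(\chi_\omega(\uxi))$ subordinate to $O(\theta^{1-n})$ sectors of aperture $O(\theta)$, with $\theta$-separated axes $\omega$. Let $H_\omega=\Op(\chi_\omega\chi_\theta q_{ij})(f,\phi)$.

On the support of the symbol of $H_\omega$, both $\uxi$ and $\ueta$ are within $O(\theta)$ of the line $\R\omega$. After we rescale their components orthogonal to $\omega$ by $\theta$, the function $\theta^{-1}\ueta\wedge\uxi$ is a polynomial with bounded coefficients. Thus the symbol, cut off to $|\ueta|,|\uxi|\simeq1$, is $\theta$ times a uniformly smooth bump function. Its kernel has $L^1$ norm $O(\theta)$, and
$$\norm{H_\omega(t)}_{L^2}\les\theta\mu\nu\,\norm{f(t)}_{L^\infty}\norm{\phi^\omega(t)}_{L^2},$$
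where $\phi^\omega$ is the Fourier restriction of $\phi$ to the sector. Note that $\sum_\omega\norm{\phi^\omega(t)}_{L^2}^2\les\norm{\phi(t)}_{L^2}^2$.

The spatial frequencies of $H_\omega$ lie within $O(\theta(\mu+\nu))$ of $\R\omega$. A point of modulus at least $\la/16$ belongs to at most $C(1+(\mu+\nu)/\la)^{n-1}\les R^2$ of these sets. By the Plancherel theorem and \eqref{sizes}, $H=\sum_\omega H_\omega$ satisfies
$$\norm{(1-P_{\leq\la/16})H}_{1,2}\les R\theta\mu^\ep e_\nu.$$
By the triangle inequality, we also have $\norm{H}_{1,2}\les\theta^{-1}\mu^\ep e_\nu$. Finally,
$$P_{\leq\la/16}(a\psi)=[P_{\leq\la/16},a]\psi=O_{\infty,2}(\la^{-1/8}e_\la).$$
These three bounds give
$$J(H)\les R\mu^\ep\big(\theta+\theta^{-1}\mu^{-1/8}\big).$$
Together with \eqref{large}, this is \eqref{goal} for $Q_{ij}$, and Lemma \ref{lemma:key} is proved.

\appendix

\section{Proof of Proposition \ref{prop:ST}}\label{app:ST}

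We use the main theorem of \cite{ST}, together with the linear estimates which are part of it.\footnote{The proof in \cite{ST} is written for a scalar unknown, and applies equally to systems with a scalar principal part. This is the form in which the theorem is used for \eqref{eq} in \cite{ICM} and \cite{AIT}. For $n=2$, it gives $L^4$ in time, which is more than we need.}

\begin{theorem}[Smith--Tataru]\label{th:ST}
Let $n\in\{2,3\}$, $\sigma,\sigma'>s_n$ and $M_1>0$. Consider the system
$$g^{\al\bt}(W)\pr_\al\pr_\bt W=q^{\al\bt}(W)(\pr_\al W,\pr_\bt W),$$
where $g$ satisfies \eqref{hyp} uniformly, and $g,q$ are bounded with all their derivatives. There are $T_1,C>0$ such that smooth data of norm at most $M_1$ in $H^\sigma\times H^{\sigma-1}$ have a smooth solution on $[0,T_1]$. Moreover, the solutions of $g^{\al\bt}(W)\pr_\al\pr_\bt\phi=0$ satisfy, for every $t_1\in[0,T_1]$,
$$\norm{(1-\Delta)^{(1-\sigma')/2}\pr\phi}_{L^2([0,T_1];L^\infty)}\leq C\norm{\phi[t_1]}_{H^1\times L^2}.$$
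\end{theorem}

Let $\sigma'=(s_n+\sigma)/2$. Differentiating \eqref{eq}, we see that
$$\square_gw=q(w)(\pr w,\pr w)+q_1(w)\pr w+q_0(w)$$
with smooth coefficients. We modify $g^{0j}$, $h^{ij}$, $q$, $q_1$, $q_0$ outside a neighborhood of $K$, so that they are globally defined and satisfy the hypotheses of Theorem \ref{th:ST}.

Fix $t_0\in[0,T)$, let $\ell=R^{-4}$, and set $W(t,x)=w(t_0+\ell t,\ell x)$ and $W'(t,x)=\ell t$. The lower order terms in the equation for $W$ are $q_1(W)\pr W\,\pr_tW'$ and $q_0(W)(\pr_tW')^2$. Thus $(W,W')$ solves a system as in Theorem \ref{th:ST}, and this system does not depend on $\ell$.

The function $W$ is bounded, and
$$\norm{\pr W(0)}_{\dot H^{\sigma-1}}\les\ell^{\sigma-n/2}R^2\leq1,\qquad0<\sigma-1<n/2.$$
Hence the data of $(W,W')$, cut off to a ball of fixed large radius about any $j\in\mathbb Z^n$, are uniformly bounded in $H^\sigma\times H^{\sigma-1}$. Let $(\chi_j)$ be a partition of unity by integer translates of a test function. By finite speed of propagation, the solution given by Theorem \ref{th:ST} agrees with $(W,W')$ over the support of $\chi_j$, for those $t\leq\min(T_1,1)$ for which $W$ is defined.

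On this time interval, we apply the linear estimate and Duhamel's formula to $\chi_j\phi$. We then sum the squares over $j$, using the localization property
$$\norm{f}_{B^{1-\sigma'}_{\infty,\infty}}\les\sup_j\norm{\chi_jf}_{B^{1-\sigma'}_{\infty,\infty}}$$
and its analogue for sums of functions with the supports of the $\chi_j$. This gives
$$\norm{\pr\phi}_{L^2B^{1-\sigma'}_{\infty,\infty}}\les\norm{(\phi,\pr\phi)}_{\infty,2}+\norm{g^{\al\bt}(W)\pr_\al\pr_\bt\phi}_{1,2}.$$
Undoing the scaling and adding $O(\ell^{-1})$ time intervals costs a bounded power of $\ell^{-1}$. Thus, on every interval $I'\subset[0,T]$,
\begin{equation}\label{STlin}
\norm{\pr\phi_\mu}_{2,\infty}\les R^N\mu^{\sigma'-1}\big(\norm{(\phi_\mu,\pr\phi_\mu)}_{\infty,2}+\norm{\square_g\phi_\mu}_{1,2}\big)
\end{equation}
with $N$ absolute. This implies the second estimate of the proposition.

Next, the standard commutator and composition estimates, see \cite[Chapter 2]{BCD}, give
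$$\norm{\square_gu_\mu(t)}_{L^2}\les\mu^{-\sigma}R\,(1+\norm{\pr w(t)}_{L^\infty}).$$
We apply \eqref{STlin} to $u_\mu$, multiply by $\mu$, and sum over $\mu$, using $\sigma'<\sigma$. Expressing $\pr_t^2u$ by the equation, we get
$$\norm{\pr w}_{L^2(I';L^\infty)}\les R^{N+1}\big(1+|I'|^{1/2}\norm{\pr w}_{L^2(I';L^\infty)}\big).$$
The last term is absorbed when $|I'|$ is at most a small multiple of $R^{-2N-2}$. Adding $O(R^{2N+2})$ such intervals gives the first estimate, and Proposition \ref{prop:ST} is proved.

\section{Proof of Lemma \ref{lemma:time}}\label{app:time}

Let $(f,\mathcal X,b)$ be either $(u_\la,L^1L^\infty,\la^\ep)$ or $(v_\la,L^2L^2,\la e_\la)$. By \eqref{coef} and \eqref{crude}, we have
$$\norm{\pr^2f}_{\mathcal X}\les b,\qquad\norm{\square_gf}_{\mathcal X}\les\la^{-1/4}b.$$
Let $k=\zeta_\la f$. The function $\zeta_\la$ differs from $1_I$ on a set of measure at most $2/\la$. We use the H\"older inequality in time, and the identity $\pr_t^2f=\go^{\al j}\pr_\al\pr_jf-\square_gf$, to get
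\begin{equation}\label{layer}
\sum_{d\leq2}\la^{2-d}\norm{\pr^dk-\pr^df}_{\mathcal X}+\norm{\square_gk}_{\mathcal X}\les\la^{-1/4}b.
\end{equation}

The function $k'=(1-S_\la)k$ has spatial frequencies at most $2\la$ and time frequencies at least $C_2\la$. Hence
$$\la^2\norm{k'}_{\mathcal X}+\la\norm{\pr k'}_{\mathcal X}\leq CC_2^{-1}\norm{\pr_t^2k'}_{\mathcal X},\qquad\norm{\pr_t^2k'}_{\mathcal X}\leq\norm{\square_gk'}_{\mathcal X}+C\la\norm{\pr k'}_{\mathcal X},$$
with $C$ independent of $C_2\geq1$. If $C_2$ is large, we deduce that
$$\sum_{d\leq2}\la^{2-d}\norm{\pr^dk'}_{\mathcal X}\les\norm{\square_gk'}_{\mathcal X}\les\norm{\square_gk}_{\mathcal X}+\norm{[S_\la,g^{\al\bt}]\pr_\al\pr_\bt k}_{\mathcal X}\les\la^{-1/4}b.$$
In the last step we used that $[S_\la,g]$ has norm $O(\la^{-1/4})$ on $\mathcal X$, by \eqref{holder}. Since $S_\la k=k-k'$, this bound and \eqref{layer} prove the lemma.

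\end{document}
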